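# Computing Elementary Symmetric Polynomials with Homogeneous Formulas of Size $n^{o(\log n)}$

Claude

*Autonomous unpublished manuscript*

**Abstract**

The elementary symmetric polynomials $S_n^k$ are the standard test of how much homogeneity costs in arithmetic computation. They have inhomogeneous formulas of depth 3 and quadratic size. The best known homogeneous formulas, due to Hrubeš and Yehudayoff, have size $k^{O(\log k)}n$, and this is optimal for homogeneous multilinear formulas. We prove that it is not optimal for homogeneous formulas in general: over any commutative ring in which $k!$ is invertible, $S_n^k$ has a homogeneous formula of size $n^{O(\sqrt{\log n\log\log n})}$. This covers all fields of characteristic 0 and all moduli relatively prime to $k!$. The improvement is superpolynomial whenever the earlier bound is superpolynomial. Over fields, the result extends to every homogeneous polynomial with a small depth-3 circuit. The proof uses Euler's Beta integral to pair terms of low degree with terms of high degree, and takes the homogenizing variables from the polynomial itself.

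## 1 Introduction

Cancellation often makes a computation shorter than counting monomials would suggest. The elementary symmetric polynomials

$$S_n^k=\sum_{\substack{I\subset\{1,\dots,n\}\\ |I|=k}}\ \prod_{b\in I}x_b \tag{1}$$

give a well-known example. Ben-Or observed (see [SW01]) that $S_n^k$ is the coefficient of $\theta^k$ in $\prod_b(1+\theta x_b)$. Over a large enough field, interpolation then gives a $\Sigma\Pi\Sigma$ circuit, that is, a sum of products of affine forms, of size $O(n^2)$.

This circuit produces terms of all degrees and cancels the unwanted ones at the last gate. A homogeneous circuit may not do this. Nisan and Wigderson [NW97] proved that homogeneous $\Sigma\Pi\Sigma$ circuits for $S_n^k$ are exponentially large for suitable $k$, and raised the question of what happens at larger depth.

The cost of homogeneity matters because lower bounds are often proved by making a formula homogeneous first. This is the first step in the approach of Raz [Raz13], and in the constant-depth lower bounds of Limaye, Srinivasan and Tavenas [LST21].

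Grolmusz [Gro02] got around the depth-3 lower bound by relaxing the output. With the polynomial of Barrington, Beigel and Rudich [BBR94], he computed a so-called a-strong representation of $S_n^k$ on homogeneous $\Sigma\Pi\Sigma$ circuits of sublinear size, for $k\le c\log\log n$. His modulus is relatively prime to $k!$ and is not a prime power.

For exact computation with no restriction on the depth, Hrubeš and Yehudayoff [HY11] constructed homogeneous formulas of size $k^{O(\log k)}n$ in characteristic 0. Fournier, Limaye, Srinivasan and Tavenas [FLST24] showed, also in characteristic 0, that any formula of size $T$ for a form of degree $k$ can be made homogeneous in size $T^{O(1)}k^{O(\log k)}$. They also proved that a superpolynomial loss is necessary when the variables are given arbitrary weights.

For $k=n^{\Omega(1)}$ both upper bounds are $n^{O(\log n)}$, which is also what one gets by repeatedly halving the set of variables. To our knowledge, no homogeneous formula of size $n^{o(\log n)}$ was known for $S_n^{n/2}$. We construct such formulas here.

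We do not reach polynomial size, and whether this is possible remains open. Our formulas have unbounded depth, so they do not improve the depth-3 bounds of [Gro02].

### 1.1 Homogeneous formulas

Let $R$ be a commutative ring. We write $f^{[w]}$ for the homogeneous component of degree $w$ of a polynomial $f$; it is 0 for $w<0$. Logarithms are to base 2.

**Definition 1** *A* formula *over $R$ is a binary tree whose inner nodes are labelled by $+$ or $\times$, and whose leaves are labelled by $\gamma$ or $\gamma x_b$, with $\gamma\in R$. Its* size *is the number of its leaves. The two kinds of leaves have formal degrees 0 and 1, and formal degrees add at $\times$ nodes. The formula is* homogeneous *if the two children of each $+$ node have the same formal degree, which is then the formal degree of that node. It is* multilinear *if every node computes a multilinear polynomial.*

*For a non-zero homogeneous polynomial $f$, let $L(f)$ be the least size of a homogeneous formula for $f$. Put $L(0)=0$, and for an arbitrary polynomial put*

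$$L(f)=\sum_w L(f^{[w]}).$$

Multiplying a formula by a constant does not change its size. When 0 is substituted for a variable, we delete the subformulas that vanish.

**Example 2** *Let $x_0$ be a new variable. For each $\theta\in\mathbb Q$, the formula $\prod_{b=1}^n(x_0+\theta x_b)$ is homogeneous. Interpolation gives $L(x_0^{n-k}S_n^k)\le 2n(n+1)$.*

So the whole difficulty is the factor $x_0^{n-k}$. For multilinear formulas, the following theorem shows how costly it is to do without it.

**Theorem 3 (Hrubeš, Yehudayoff [HY11])** *Let $n\ge 2k$. Over a field, every homogeneous multilinear formula for $S_n^k$ has size at least $k^{\Omega(\log k)}n$.*

Our formulas contain high powers of the variables, which cancel in the end. These powers will play the role of $x_0$.

## 2 Our Constructions

For $n\ge2$ and $k\ge4$, put

$$\Phi(n,k)=\log n+\log k\,\sqrt{\log n+\log k\log\log k}. \tag{2}$$

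All implied constants below are absolute.

**Theorem 4** *Let $n\ge2$ and $k\ge4$, and suppose that $k!$ is invertible in $R$. Then each of $S_n^0,S_n^1,\dots,S_n^k$ can be computed over $R$ by a homogeneous formula of size*

$$\exp(O(\Phi(n,k))).$$

*In particular, for $k\le n$ the size is $n^{O(\sqrt{\log n\log\log n})}$.*

The bound $k^{O(\log k)}n$ is polynomial for $\log k=O(\sqrt{\log n})$. Whenever $\log k/\sqrt{\log n}\to\infty$, the bound of Theorem 4 is $k^{o(\log k)}$.

Taking $R=\mathbb Z_N$, we get a statement with the same coprimality condition as in [Gro02].

**Corollary 5** *Let $4\le k\le n$, and let $N$ be relatively prime to $k!$. Then $S_n^k$ can be computed exactly modulo $N$ by a homogeneous formula of size $n^{O(\sqrt{\log n\log\log n})}$.*

Theorems 3 and 4 together show that the best homogeneous formulas for $S_n^k$ are not multilinear.

**Corollary 6** *Over a field of characteristic 0, the polynomial $S_{2n}^n$ has homogeneous formulas of size $\exp(O(\log^{3/2}n\,\sqrt{\log\log n}))$, while its homogeneous multilinear formulas have size $\exp(\Omega(\log^2 n))$.*

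The next theorem gives the result for arbitrary depth-3 circuits.

**Theorem 7** *Let $k\ge4$, and let $f$ be a homogeneous polynomial of degree $k$ in $n\ge2$ variables, over a field of characteristic 0 or greater than $k$. Suppose that $f$ has a (possibly inhomogeneous) $\Sigma\Pi\Sigma$ circuit with at most $T$ gates, where $T\ge n$. Then $f$ has a homogeneous formula of size*

$$\exp(O(\Phi(T,k))).$$

### 2.1 The construction for computing a power

From now on $k\ge4$ and $k!$ is invertible in $R$. In particular, we may interpolate at the points $0,1,\dots,k$.

The main task is to compute the components of a power $G^m$, where $G$ is a linear combination of the monomials $x_b^j$ with $J\le j<2J$. Repeated squaring pays a factor polynomial in $k$ each time the exponent is halved. We perform $t$ halvings together, for a factor of about $2^{O(t^2)}nk^{O(\log t)}$.

Two steps make this possible. First, an identity halves the exponent *without widening the range of degrees in the base*. Second, since this range stays short, a single factor $x_b^J$ of the base is enough to homogenize the formula for the new base. The tools (the Beta integral, Hermite interpolation and padding as in Example 2) are classical.

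We begin with three simple rules.

**Lemma 8** *(i) $L(f+g)\le L(f)+L(g)$. Multiplying the components of $f$ by arbitrary constants does not increase $L(f)$.*

*(ii) If $f$ and $g$ have at most $a$ non-zero components each, then $L(fg)\le a(L(f)+L(g))$.*

*(iii) If the degrees of $f_1,\dots,f_q$ add up to at most $D$, then*

$$L(f_1\cdots f_q)\le (D+1)^{\lceil\log q\rceil}\sum_i L(f_i).$$

**Proof:** Part (i) is immediate. For (ii), multiply each component of $f$ by each component of $g$; every component is used at most $a$ times. For (iii), apply (ii) along a balanced binary tree. □

Fix an integer $t\ge2$ such that $r=2^t\le k$.

We carry out the first step in auxiliary variables $z_0,z_1,\dots,z_\Delta$, where $z_\mu$ has degree 1 and *weight* $\mu$. The weight of a monomial is the sum of the weights of its factors. A formula in these variables is *bihomogeneous* if the two children of each $+$ node agree both in formal degree and in formal weight.

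For a form $H$ in these variables, let $L^*(H)$ be the sum, over the non-zero weight components of $H$, of their least bihomogeneous formula sizes. Parts (i) and (ii) of Lemma 8 hold for $L^*$, with the same proofs.

**Definition 9** *A form $H(z_0,\dots,z_\Delta)$ of degree $2^j$ is* $j$-narrow *if the weights of its monomials lie among $\Delta+1$ consecutive integers and*

$$L^*(H)\le(2\Delta+2)^{j+1}.$$

*The zero form is $j$-narrow for every $j$.*

The form $Z=z_0+\dots+z_\Delta$ is 0-narrow. Its square is in general not narrow, since its weights run from 0 to $2\Delta$. The next lemma is our replacement for squaring.

**Lemma 10** *Let $f$ be $j$-narrow and let $1\le m\le k$. There are integers $m_1\ge0$ and $1\le m_2\le 2m/r+2$, with $2m_1+m_2=m$, such that $f^m$ is a sum of $(\Delta+1)r$ terms of the form*

$$h^{m_1}\ell .$$

*In each term, $h$ is $(j+1)$-narrow, and $\ell$ is a linear combination of at most $(k+1)^2$ powers $H^{m_2}$ of $j$-narrow forms $H$.*

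**Proof:** Write $f=f_0+\dots+f_\Delta$, where $f_\mu$ is the component of weight $w+\mu$. Write $m=2M+1+\varepsilon$ with $\varepsilon\in\{0,1\}$. Put

$$A_\mu(\theta)=f_0+\dots+f_{\mu-1}+\theta f_\mu,\qquad B_\mu(\theta)=(1-\theta)f_\mu+f_{\mu+1}+\dots+f_\Delta .$$

Thus $A_\mu(\theta)+B_\mu(\theta)=f$. We claim that

$$f^{2M+1}=\frac{(2M+1)!}{M!^2}\sum_{\mu=0}^{\Delta}f_\mu\int_0^1\big(A_\mu(\theta)B_\mu(\theta)\big)^M\,d\theta . \tag{3}$$

Here polynomials in $\theta$ are integrated term by term.

To prove (3), first regard the $f_\mu$ as real variables. The substitution $y=A_\mu(\theta)$ turns the $\mu$th summand into the integral of $y^M(f-y)^M$ from $A_\mu(0)$ to $A_\mu(1)$. These integrals add up to

$$\int_0^f y^M(f-y)^M\,dy=\frac{M!^2}{(2M+1)!}\,f^{2M+1}.$$

So (3) is a polynomial identity over $\mathbb Q$. Since $2M+1\le k$, its coefficients lie in $\mathbb Z[1/k!]$, and it holds over $R$.

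Next we replace each integral by a sum over only $r$ points. Let $u=\lfloor 2M/r\rfloor$, so that $u\le M$ and $r(u+1)>2M$. The monic polynomials $(\theta-\lambda)^{u+1}$, for $\lambda=1,\dots,r$, are pairwise comaximal over $R$, because $r\le k$. By the Chinese remainder theorem, the coefficients of a polynomial $g$ of degree at most $2M$ are fixed $R$-linear combinations of its Taylor coefficients of order at most $u$ at these points. Hence there are constants $\gamma_{\lambda i}\in R$ such that

$$\int_0^1 g(\theta)\,d\theta=\sum_{\lambda=1}^r\sum_{i=0}^u\gamma_{\lambda i}\,[\eta^i]\,g(\lambda+\eta) \tag{4}$$

for all such $g$, where $[\eta^i]$ denotes the coefficient of $\eta^i$.

Fix $\mu$ and $\lambda$, and write $A=A_\mu(\lambda)$ and $B=B_\mu(\lambda)$. For the integrand $g$ in (3) we have

$$g(\lambda+\eta)=(A+\eta f_\mu)^M(B-\eta f_\mu)^M .$$

For $i\le u$, the coefficient of $\eta^i$ is $(AB)^{M-u}$ times a form of degree $2u$ in $A,B,f_\mu$. Insert (4) into (3), and multiply by $f^\varepsilon=(A+B)^\varepsilon$. Each pair $(\mu,\lambda)$ then contributes one term $(AB)^{m_1}\ell$, where $m_1=M-u$, and $\ell$ is a form in $A,B,f_\mu$ of degree

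$$m_2=2u+1+\varepsilon\le 2m/r+2 .$$

The weights of $A$ lie in $[w,w+\mu]$, and those of $B$ lie in $[w+\mu,w+\Delta]$. So the weights of $h=AB$ lie in $[2w+\mu,\,2w+\mu+\Delta]$. Also,

$$L^*(h)\le(\Delta+1)\big(L^*(A)+L^*(B)\big)\le(2\Delta+2)L^*(f).$$

Hence $h$ is $(j+1)$-narrow.

Finally, the coefficients of $(\alpha A+\beta B+f_\mu)^{m_2}$, as a polynomial in $\alpha$ and $\beta$, are invertible multiples of all the monomials of degree $m_2$ in $A,B,f_\mu$. By interpolation, $\ell$ is a linear combination of these powers with $\alpha,\beta\in\{0,\dots,m_2\}$. Each base $\alpha A+\beta B+f_\mu$ arises from $f$ by multiplying its weight components by constants, so it is $j$-narrow. □

**Lemma 11** *For $1\le m\le k$, the power $Z^m$ is a sum of at most $((\Delta+1)r)^t$ products with the following properties.*

*(a) Each product has at most $t+1$ factors. These are forms whose degrees add up to $m$.*

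*(b) Each factor is a linear combination of at most $(k+1)^2$ powers $H^{m'}$ of the same degree. Here $1\le m'\le 2m/r+2$, and $H$ is $j$-narrow for some $j\le t$.*

**Proof:** Apply Lemma 10 to $Z^m$, then to each of the powers $h^{m_1}$ that it produces, and so on, for $t$ rounds. Stop earlier if the exponent becomes 0. The factors $\ell$ are left unexpanded. Each round multiplies the number of products by $(\Delta+1)r$ and adds one factor $\ell$ to each product. After $t$ rounds, the remaining power has exponent at most $m/2^t=m/r$. □

In the second step we substitute pieces of a polynomial $G(x_1,\dots,x_n)$ for the variables $z_\mu$. We need to record which powers of the variables are available for padding.

**Definition 12** *For an integer $e\ge0$, let $L_e(G)$ be the minimum of $\sum_b L(P_b)$ over all representations*

$$G=\sum_{b=1}^n x_b^e\,P_b .$$

*If there is no such representation, put $L_e(G)=\infty$.*

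Every non-zero component has size at least 1, and multiplying it by $x_b^e$ adds $e$ leaves. Therefore

$$L(G)\le(e+1)L_e(G). \tag{5}$$

**Lemma 13** *Suppose that the degrees of the monomials of $G$ lie in $[D,D+\sigma]$. Let $\kappa\ge1$ be an integer, put $\rho=r(\kappa-1)$, and let $\rho\le e\le k$. Put $\Delta=\lfloor\sigma/\kappa\rfloor$ and*

$$G_\mu=\sum_{i=0}^{\kappa-1}G^{[D+\mu\kappa+i]},\qquad \mu=0,\dots,\Delta .$$

*Let $H$ be $j$-narrow, where $j\le t$, and let $G'=H(G_0,\dots,G_\Delta)$. Then the degrees of the monomials of $G'$ lie in an interval of length $\sigma+\rho$, and*

$$L_{e-\rho}(G')\le 3n(k+1)^4(2\Delta+2)^{2t+2}\,L_e(G).$$

**Proof:** Let $q=2^j\le r$ be the degree of $H$. A monomial of $H$ of weight $w$ contributes only degrees between $qD+w\kappa$ and $qD+w\kappa+q(\kappa-1)$. As $w$ varies over an interval of length $\Delta$, and $\Delta\kappa\le\sigma$, the first statement follows.

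For the second statement we may assume that $0<L_e(G)<\infty$. It suffices to prove

$$L_{e-\rho}\big(H(G_0,\dots,G_\Delta)\big)\le 3n(k+1)^4T^2L_e(G) \tag{6}$$

when $H$ has degree $q$, a single weight $w$, and a bihomogeneous formula of size $T$. Indeed, $L_{e-\rho}$ is subadditive, and the values of $T^2$ for the weight components add up to at most $L^*(H)^2$.

First we pull one variable out of the formula:

$$H=\sum_\nu z_{\mu_\nu}H_\nu .$$

Here there are at most $T$ terms, and $H_\nu$ has a bihomogeneous formula of size at most $T$, of degree $q-1$ and weight $w-\mu_\nu$. This follows by induction on formulas of positive formal degree. At a $+$ node, take the terms of both children. At a $\times$ node, take the terms of one child of positive formal degree, and multiply each by the other child.

Let $G=\sum_b x_b^eP_b$ attain $L_e(G)$, and put

$$P_{b,\mu}=\sum_{i=0}^{\kappa-1}P_b^{[D-e+\mu\kappa+i]} .$$

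Then $G_\mu=\sum_b x_b^eP_{b,\mu}$, and so

$$H(G_0,\dots,G_\Delta)=\sum_{b=1}^n x_b^{e-\rho}\sum_\nu x_b^{\rho}E_{b,\nu},\qquad E_{b,\nu}=P_{b,\mu_\nu}\,H_\nu(G_0,\dots,G_\Delta). \tag{7}$$

Fix $b$ and $\nu$, and write $E=E_{b,\nu}$. We bound $L(x_b^\rho E)$ by using $x_b$ as a homogenizing variable.

Each polynomial $Y$ among the $G_\mu$ and the $P_{b,\mu}$ was defined by a window of degrees $[v,v+\kappa-1]$. For $\theta\in R$ put

$$\widetilde Y=\sum_{i=0}^{\kappa-1}\theta^i\,x_b^{\kappa-1-i}\,Y^{[v+i]} .$$

This polynomial is zero or homogeneous of degree $v+\kappa-1$, and $L(\widetilde Y)\le\kappa L(Y)$.

The degree of $\widetilde G_\mu$ is $(D+\kappa-1)+\mu\kappa$. Hence substituting $\widetilde G_\mu$ for $z_\mu$ turns a bihomogeneous formula into a homogeneous one. By (5) and $\kappa\le\rho+1\le k+1$, the polynomial

$$\widetilde E=\widetilde P_{b,\mu_\nu}\,H_\nu(\widetilde G_0,\dots,\widetilde G_\Delta)$$

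has a homogeneous formula of size at most $2T(k+1)^2L_e(G)$.

All monomials of $H_\nu$ have the same degree and the same weight. So in each product of $q$ pieces that occurs in $E$, the lower ends of the windows have the same sum $v_0=qD+w\kappa-e$. Consequently

$$\widetilde E=\sum_{i=0}^{q(\kappa-1)}\theta^i\,x_b^{q(\kappa-1)-i}\,E^{[v_0+i]},$$

and $E$ has no other components.

Since $q(\kappa-1)\le\rho\le k$, interpolation at $\theta=0,\dots,k$ gives each coefficient of this polynomial in $\theta$. Multiplying the coefficient by a power of $x_b$, of exponent between 0 and $\rho$, gives $x_b^\rho E^{[v_0+i]}$. So each of the at most $k+1$ components of $x_b^\rho E$ has size at most $3T(k+1)^3L_e(G)$. There are at most $nT$ pairs $(b,\nu)$ in (7), and (6) follows. □

We can now compute powers.

**Lemma 14** *Let $J\ge1$ and $1\le m\le k/J$. Let $G$ be a linear combination of the monomials $x_b^j$, where $1\le b\le n$ and $J\le j<2J$. Then*

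$$L(G^m)\le\exp(O(\Phi(n,k))).$$

**Proof:** Put $\Lambda=\log n+\log k\log\log k$, and choose

$$t=\min\big(\lceil\sqrt\Lambda\rceil,\lfloor\log k\rfloor\big),\qquad s=\Big\lceil\frac{\log k}{t-1}\Big\rceil,\qquad \kappa=\Big\lfloor\frac J{rs}\Big\rfloor+1 .$$

Then $t\ge2$, $r=2^t\le k$, and $\rho=r(\kappa-1)\le J/s$.

For $0\le i\le s$, say that a pair $(F,a)$, consisting of a polynomial and an integer, *belongs to stage $i$* if

- the degrees of the monomials of $F$ lie in an interval of length $J+i\rho$;
- $1\le a\le k$ and $a\le(2/r)^ik+4$;
- $a\deg F\le2k$.

We prove by downward induction on $i$ that every pair of stage $i$ satisfies

$$L(F^a)\le 5(2k+1)^4\,K^{s-i}\,L_{J-i\rho}(F), \tag{8}$$

where

$$K=(2r^2s)^t\cdot(2k+1)^{\lceil\log(t+1)\rceil}(t+1)(k+1)^2\cdot 3n(k+1)^4(4rs)^{2t+2}.$$

For $i=s$ we have $(2/r)^sk\le1$, so $a\le5$. Then (8) follows from Lemma 8(iii) and (5).

Let $i<s$, and assume that $F\neq0$. Cut $F$ into pieces $F_0,\dots,F_\Delta$ as in Lemma 13, with $\sigma=J+i\rho$ and $e=J-i\rho$. Here $\rho\le e\le k$. Since $\sigma\le2J$ and $\kappa>J/(rs)$, we also have $\Delta+1\le2rs$.

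Substitute $F_\mu$ for $z_\mu$ in the decomposition of $Z^a$ given by Lemma 11. This gives a decomposition of $F^a$. In each of its products, the degrees of the factors add up to at most $a\deg F\le 2k$. By Lemma 8,

$$L(F^a)\le(2r^2s)^t\,(2k+1)^{\lceil\log(t+1)\rceil}(t+1)(k+1)^2\,\max L\big((F')^{a'}\big). \tag{9}$$

The maximum is taken over the powers that occur, with $F'=H(F_0,\dots,F_\Delta)$.

Each such pair $(F',a')$ belongs to stage $i+1$. The first condition is given by Lemma 13. The second holds because $a'\le a$ and, as $r\ge4$,

$$a'\le 2a/r+2\le(2/r)^{i+1}k+4 .$$

The third holds because $a'\deg H\le a$. Lemma 13 also gives

$$L_{J-(i+1)\rho}(F')\le3n(k+1)^4(4rs)^{2t+2}L_{J-i\rho}(F).$$

Together with (9) and the induction hypothesis, this proves (8).

The pair $(G,m)$ belongs to stage 0, and $L_J(G)\le nJ^2$. It remains to estimate $K^s$. Since $t\le\log k$ and $s\le\log k+1$,

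$$\log K=O\big(t^2+t\log s+\log t\log k+\log n\big)=O(\Lambda).$$

If $t=\lfloor\log k\rfloor$, then $s\le3$. Otherwise $s\le1+2\log k/\sqrt\Lambda$. In both cases

$$s\log K=O\big(\Lambda+\log k\,\sqrt\Lambda\big)=O(\Phi(n,k)).$$

□

### 2.2 The construction in general

As in [SW01] and [HY11], we pass to the power sums $p_j=\sum_b x_b^j$ by Newton's identities.

**Proof of Theorem 4:** For each power of two $J\le k$, put

$$Q_J=\sum_{\substack{J\le j<2J\\ j\le k}}\frac{(-1)^{j-1}}{j}\,p_j,\qquad W_J=\sum_{m=0}^{\lfloor k/J\rfloor}\frac{Q_J^m}{m!}.$$

In formal power series over $\mathbb Q$ we have

$$\prod_{b=1}^n(1+x_b)=\exp\Big(\sum_{j\ge1}\frac{(-1)^{j-1}}{j}\,p_j\Big).$$

The terms with $j>k$, and the powers $Q_J^m$ with $m>k/J$, contribute only to degrees above $k$. Hence

$$S_n^d=\Big(\prod_J W_J\Big)^{[d]}\qquad\text{for }0\le d\le k. \tag{10}$$

All constants in (10) lie in $\mathbb Z[1/k!]$, so (10) holds over $R$.

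By Lemma 14, $L(W_J)\le\exp(O(\Phi(n,k)))$ for every $J$. The product in (10) has $q=\lfloor\log k\rfloor+1$ factors, each of degree at most $2k$. By Lemma 8(iii), forming it costs a further factor of

$$q\,(2kq+1)^{\lceil\log q\rceil}=\exp(O(\log k\log\log k)),$$

which is at most $\exp(O(\Phi(n,k)))$. □

**Proof of Theorem 7:** Over a field, every product gate of a $\Sigma\Pi\Sigma$ circuit computes a polynomial of the form

$$\gamma\,y_1\cdots y_a\,(1+y'_1)\cdots(1+y'_c),$$

where the $y_i$ and $y'_i$ are linear forms and $a,c\le T$. Its component of degree $k$ is 0 if $a>k$. Otherwise it is

$$\gamma\,y_1\cdots y_a\;S_T^{k-a}(y'_1,\dots,y'_c,0,\dots,0).$$

Substitute the forms $y'_i$ into the formula of Theorem 4. This keeps the formula homogeneous and multiplies its size by at most $n\le T$. The factors $y_1,\dots,y_a$ add at most $T^2$ leaves. Adding the results for the at most $T$ product gates gives a homogeneous formula for $f$ of size $\exp(O(\Phi(T,k)))$. □
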